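\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Frac}{Frac}

\title{Stable birational types of cubic threefolds\\ in arbitrary characteristic}
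\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that over an uncountable algebraically closed field of any characteristic, a very general cubic threefold has no decomposition of the diagonal and hence is not stably rational. Moreover, it is stably birational to at most countably many smooth cubic threefolds. Both results come from a parity theorem for curves on the intermediate Jacobian, which also holds on very general principally polarized abelian varieties of dimension at least four. Over $\C$, these results are due to Engel, de Gaay Fortman and Schreieder, and to Voisin. Our proof is different and includes characteristic two.
\end{abstract}

\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

Shinder \cite{Shi} in characteristic zero, and Schreieder \cite{Sch-var} in general, showed that the stable birational type of hypersurfaces of a given degree and dimension varies as soon as one of them has no decomposition of the diagonal. Over $\C$, this hypothesis is now known in all degrees $d\geq4$, see \cite{Tot,Sch-slopes,Hot,BBPZ}. Cubics have resisted the specialization method behind these results, because a cubic which acquires a node becomes rational. By a new argument, Engel, de Gaay Fortman and Schreieder \cite{EGFS} settled the case of complex cubic threefolds. In positive characteristic, smooth cubic threefolds are known to be irrational \cite{Mur,Ciu}. To our knowledge, however, no smooth cubic of dimension at least two over an algebraically closed field of positive characteristic was known to be stably irrational.

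In this paper we solve the stable rationality problem for very general cubic threefolds in every characteristic.

\begin{theorem}\label{thm:cubic}
Let $k$ be an uncountable algebraically closed field. A very general cubic threefold $X\subset\CP^4_k$ has no decomposition of the diagonal. In particular, $X$ is neither stably rational nor retract rational.
\end{theorem}

Here and below, it is enough that the coefficients of $X$ are algebraically independent over the prime field. Since decompositions of the diagonal specialize, the theorem in any one positive characteristic implies the theorem over $\C$. There is no such implication in the opposite direction.

Quartic threefolds are covered by \cite{Sch-slopes} if $\operatorname{char}k\neq2$ and by \cite{Tot} if $\operatorname{char}k=2$, cf.\ the proof of \cite[Theorem 5.2]{Sch-var}. Threefolds of higher degree carry a non-zero three-form. We thus obtain the following.

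\begin{corollary}
Over any uncountable algebraically closed field, a very general hypersurface of degree $d$ in $\CP^4$ is stably rational if and only if $d\leq2$.
\end{corollary}

Let $H_{d,n}$ be the coarse moduli space of smooth hypersurfaces of degree $d$ and dimension $n$, and let $\sim$ denote stable birational equivalence. In \cite[Question 6.1]{Sch-var}, Schreieder asks for the dimension of $H_{d,n}(k)/\!\sim$, defined as the least dimension of a closed subset that meets every equivalence class. For cubic threefolds, we show that it is as large as possible.

\begin{theorem}\label{thm:variation}
Let $k$ be an uncountable algebraically closed field and let $X$ be a very general cubic threefold over $k$. If a smooth cubic threefold $Y$ is stably birational to $X$, then the intermediate Jacobians of $X$ and $Y$ are isogenous. Up to isomorphism, there are at most countably many such $Y$, and $H_{3,3}(k)/\!\sim$ has dimension $10=\dim H_{3,3}$.
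\end{theorem}

For $k=\C$, Voisin \cite{Voi26} deduced the isogeny from \cite{EGFS} and proved the stronger conclusion $Y\simeq X$. As in her work \cite{Voi17,Voi26}, we derive both theorems from a statement about curves on abelian varieties.

\begin{theorem}\label{thm:abelian}
Let $k$ be an uncountable algebraically closed field. Let $(A,\Theta)$ be a very general principally polarized abelian variety of dimension $g\geq4$ over $k$, or the intermediate Jacobian of a very general cubic threefold over $k$, in which case $g=5$. Then $\Theta\cdot C$ is divisible by $2g$ for every curve $C\subset A$.
\end{theorem}

The minimal class $\Theta^{g-1}/(g-1)!$ has degree $g$, so no odd multiple of it is algebraic. In odd characteristic, this shows that the integral Tate conjecture at the prime $2$ fails for one-cycles on abelian varieties over finitely generated fields, even after passing to the algebraic closure. For $k=\C$, Theorem \ref{thm:abelian} is contained in \cite[Theorems 1.1 and 1.3]{EGFS}.

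We deduce Theorem \ref{thm:abelian} from Theorem \ref{thm:degeneration} below, which concerns totally degenerating abelian varieties over a base with many parameters. The choice of these degenerations, and the insight that the non-planarity of $K_5$ and $K_{3,3}$ obstructs the minimal class, are taken from \cite{EGFS}. The main difficulty is that a curve on the geometric generic fibre spreads out only over an uncontrolled cover of the base, and then has many different limits. In \cite{EGFS}, these limits are compared by resolving the cover and constructing explicit semistable models of the abelian varieties over it. The monodromy is studied on Betti homology with coefficients in $\Z_{(2)}$. In positive characteristic, the cover may be wild or inseparable, and no resolution is available. In characteristic two, there is no suitable $2$-adic \'etale cohomology either.

We use neither a resolution nor a compactified model of the abelian varieties. Instead, we attach to each limit curve an iterated integral on its dual graph. Such integrals appear in \cite{CK}, and the invariant that we extract is a relative of the tropical Ceresa invariants of Zharkov \cite{Zha} and Corey, Ellenberg and Li \cite{CEL}. The new point is that, for our degenerations, this invariant is rigid. This rests on Lemma \ref{lem:rigid}, an elementary counterpart of the vanishing of infinitesimal invariants of normal functions in the work of Green, Voisin and Nori, cf.\ \cite{Nor}. Grothendieck's connectedness theorem then allows us to compare the different limits. The argument is the same in all characteristics, and so it also gives a short new proof over $\C$.

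\section{Notations}\label{sec:notations}

A property holds for a very general point of a variety over an uncountable field if it holds outside a countable union of proper closed subsets. A smooth projective variety $X$ over an algebraically closed field has a decomposition of the diagonal if $\Delta_X=X\times x+Z$ in the Chow group of $X\times X$, for a point $x$ and a cycle $Z$ whose support does not dominate the first factor. Stably rational and retract rational varieties have one, see \cite[Lemme 1.5]{CTP}. The letter $\ell$ denotes a prime that is invertible on the schemes at hand, and we omit Tate twists.

We identify a principally polarized abelian variety $(A,\Theta)$ with its dual. A homomorphism $h:A\to A'$ of such varieties then has a transpose $h^\vee:A'\to A$. A morphism from a smooth projective connected curve $C$ to $A$ induces a homomorphism $h:JC\to A$, and every homomorphism arises in this way. If $\End(A)=\Z$ and $\dim A=g$, then $hh^\vee$ is an integer and $\deg\Theta|_C=g\cdot hh^\vee$.

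\begin{definition}
A principally polarized abelian variety $A$ over an algebraically closed field is \emph{even} if $\End(A)=\Z$ and the integer $hh^\vee$ is even for all $C$ and $h$ as above.
\end{definition}

Equivalently, $\End(A)=\Z$ and $\Theta\cdot z\in2g\Z$ for every one-cycle $z$. This property is invariant under extensions of algebraically closed fields. Since endomorphisms and cycles specialize, the geometric generic fibre of a principally polarized abelian scheme over a variety is even as soon as one geometric fibre is.

An alteration of an integral noetherian scheme $B$ is a proper, surjective and generically finite morphism $B'\to B$ with $B'$ integral. For a geometric point $b$ of a scheme, $\OO_b$ denotes the strict henselization at $b$. A specialization $b'\rightsquigarrow b$ is a geometric point $b'$ of $\Spec\OO_b$. Any two geometric points of a connected noetherian scheme are joined by a finite zigzag of specializations. We will use the following standard results.

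\begin{enumerate}
\item[(A)] Over a normal integral noetherian base, a homomorphism between the generic fibres of two semi-abelian schemes extends uniquely \cite[I.2.7]{FC}.

\item[(B)] Consider a semi-abelian scheme over a discrete valuation ring, with valuation $v$ and principally polarized abelian generic fibre $A$. Let $M$ be the cocharacter lattice of the toric part of the geometric special fibre. The monodromy pairing is a positive definite symmetric tensor $q_A\in M\otimes M$. Via $M\otimes\Z_\ell\subset T_\ell A$ and the Weil pairing, it is the logarithm of the action of inertia. It satisfies
$$(h\otimes1)\,q_A=(1\otimes h^\vee)\,q_{A'}\quad\text{for } h:A\to A'.$$
For the Jacobian of a stable curve, $M$ is the first cohomology of the dual graph, and a node $e$ with local equation $xy=f$ contributes $v(f)\,e\otimes e$ to the pairing. See \cite[IX, \S\S9--12]{SGA7} and \cite[III.8]{FC}.

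\item[(C)] A connected proper scheme over a henselian local ring has connected closed fibre. If the ring is noetherian and complete, then every finite \'etale cover of the closed fibre extends to the whole scheme \cite[IX.1.10]{SGA1}.

\item[(D)] Let $R$ be a complete noetherian local domain and let $t\neq0$ be a non-unit. Any two minimal primes of $tR$ are joined by a sequence of minimal primes of $tR$ in which consecutive members lie in a common prime of height two. This is a case of Grothendieck's connectedness theorem \cite[XIII.2.1]{SGA2}.
\end{enumerate}

\section{Iterated integrals on graphs}

This section contains the linear algebra and combinatorics needed for Theorem \ref{thm:degeneration}.

\subsection{Two configurations of vectors}

Let $N=\{x\in\Z^{g+1}\mid\sum x_i=0\}$ and $V=N/2N\subset\F_2^{g+1}$, and let $\epsilon_i$ be the standard basis vectors of $\Z^{g+1}$. Throughout the paper, $S\subset N$ is one of the following sets.
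\begin{itemize}
\item Type $K_{g+1}$, where $g\geq4$: the vectors $\epsilon_i-\epsilon_j$ with $i<j$.
\item Type $R_{10}$, where $g=5$: the nine vectors $s_{ij}=\epsilon_i-\epsilon_j$ with $i\leq3<j$, together with $s_0=(1,1,1,-1,-1,-1)$.
\end{itemize}
The second set is the unimodular realization of the matroid $R_{10}$. The injection $x\mapsto(x_1+x_2+x_3)s_0-2x$ maps $\pm S$ onto the twenty permutations of $s_0$. Hence the automorphisms of $(N,\pm S)$ permute the ten pairs $\pm s$ transitively.

In both cases, $S$ consists of primitive vectors, any two of which are linearly independent in $V$. Moreover, an endomorphism of $N$ for which every $s\in S$ is an eigenvector is a scalar. Indeed, the edges of a circuit of the graph $K_{g+1}$, resp.\ $K_{3,3}$, must have the same eigenvalue, and any two edges lie on a common circuit.

\begin{lemma}\label{lem:rigid}
Let $\delta:N_\Q\to\bigwedge^2N_\Q$ be linear. If the vectors $s\wedge\delta(s)$, $s\in S$, span a subspace of dimension at most one in $\bigwedge^3N_\Q$, then they all vanish.
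\end{lemma}

\begin{proof}
Write $s\wedge\delta(s)=\xi_s\,\omega$ with $\xi_s\in\Q$ and $\omega\neq0$. As $g\geq4$, the linear map $x\mapsto x\wedge\omega$ is non-zero.

In type $K_{g+1}$, evaluation on $S$ identifies the quadratic forms on $N_\Q$ with $\Q^S$. So there is a quadratic form $\xi$ with $x\wedge\delta(x)=\xi(x)\,\omega$ for all $x$. Wedging with $x$ gives $\xi(x)\,x\wedge\omega=0$, whence $\xi=0$.

In type $R_{10}$, we may assume by symmetry that $s_0\wedge\omega\neq0$. Then $\xi_{s_0}=0$, that is, $\delta(s_0)\in s_0\wedge N_\Q$. Thus $\delta$ induces a map $\bar\delta:\bar N\to\bigwedge^2\bar N$ on the four-dimensional space $\bar N=N_\Q/\Q s_0$, and $\omega$ has non-zero image $\bar\omega\in\bigwedge^3\bar N$. Each row and each column of
$$
\begin{pmatrix}s_{14}&s_{25}&s_{36}\\ s_{26}&s_{34}&s_{15}\\ s_{35}&s_{16}&s_{24}\end{pmatrix}
$$
has sum $s_0$. Hence there is an isomorphism $\bar N\simeq\Q^2\otimes\Q^2$ which takes these nine entries to the tensors $u_i\otimes u_j$, where $u_1,u_2,u_3$ span $\Q^2$ and have sum zero. Evaluation at the pairs $(u_i,u_j)$ identifies the forms of bidegree $(2,2)$ on $\Q^2\times\Q^2$ with $\Q^9$. So the remaining $\xi_s$ are the values of such a form $\xi$, and
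$$(x\otimes y)\wedge\bar\delta(x\otimes y)=\xi(x,y)\,\bar\omega\quad\text{for all }x,y.$$
Wedging with $x\otimes y$ shows that the product of $\xi$ with the non-zero bilinear form $(x\otimes y)\wedge\bar\omega$ vanishes. Thus $\xi=0$.
\end{proof}

The next lemma is a form of van Kampen's obstruction to planarity. It replaces the rank computations for Albanese graphs in \cite{EGFS}.

\begin{lemma}\label{lem:vK}
Let $\mu:V\times V\to V$ be symmetric and bilinear, with $\mu(x,x)=x$ for all $x$. Then there are no linear maps $\nu_s:V\to V$, $s\in S$, such that
$$\mu(s,s')+\nu_s(s')+\nu_{s'}(s)\in\langle s,s'\rangle\quad\text{for all }s\neq s'.$$
\end{lemma}

\begin{proof}
Suppose that such maps exist. For $s\neq s'$, write the left-hand side as $c_{ss'}\,s+c_{s's}\,s'$, and put $c_{ss}=0$. For $s=s'$, the left-hand side equals $s$.

The set $S$ contains the edges of a graph $H$, which is $K_5$ or $K_{3,3}$. A vector $z=(z_s)$ over $\F_2$, indexed by these edges, is a cycle of $H$ if and only if $\sum z_ss=0$ in $V$. Put $c_s(z)=\sum_{s'}c_{ss'}z_{s'}$. Given two cycles $z,z'$, multiply the above expressions by $z_sz'_{s'}$ and sum over all $s,s'$. By bilinearity, we find
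$$0=\sum_s\big(z_s\,c_s(z')+z'_s\,c_s(z)+z_sz'_s\big)\,s .$$
For a vertex $v$ of $H$, put $B_v(z,z')=\sum_{s\ni v}z_s\,c_s(z')$. The $v$-th coordinate of the last equation reads
\begin{equation}\label{eq:Bv}
B_v(z,z')+B_v(z',z)=\sum_{s\ni v}z_sz'_s .
\end{equation}
By definition, $B_v(z,z')$ depends on $z$ only through its restriction to the edges at $v$. By \eqref{eq:Bv}, the same holds for $z'$. Moreover, $\sum_vB_v=0$, because every edge has two ends.

For $H=K_{3,3}$, let $z_{ij}$ be the square on the vertices $i,j,3,6$, and put
$$b_v=B_v(z_{14},z_{25})+B_v(z_{15},z_{24}).$$
If $v\neq3,6$, then each term involves a cycle that avoids $v$, and so $b_v=0$. At $v=6$, the restriction of $z_{ij}$ depends only on $i$, so the two terms cancel. At $v=3$, it depends only on $j$, and \eqref{eq:Bv} gives $b_3=1$.

For $H=K_5$, let $z_{ij}$ be the triangle on $i,j,5$, and put
$$b_v=B_v(z_{12},z_{34})+B_v(z_{13},z_{24})+B_v(z_{14},z_{23}).$$
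As before, $b_v=0$ for $v\neq5$. If $x,y,w$ are the restrictions of $z_{12},z_{13},z_{14}$ to the edges at $5$, then $z_{34},z_{24},z_{23}$ restrict to $y+w$, $x+w$, $x+y$. Thus \eqref{eq:Bv} gives $b_5=1+1+1=1$.

In both cases $\sum_vb_v=1$, a contradiction.
\end{proof}

\subsection{Marked graphs and a reciprocity law}

Let $G$ be a finite connected oriented graph with a base vertex. An edge $e$ runs from $e^-$ to $e^+$. Let $C^0(G)$ be the group of integer valued functions on the vertices which vanish at the base vertex, and let $C^1(G)$ be the group of integer valued functions on the edges. The differential $dc(e)=c(e^+)-c(e^-)$ is injective, with cokernel $H^1(G)$.

Fix an odd integer $m$. A \emph{marking} of $G$ is a pair of homomorphisms
$$N\xrightarrow{\ \lambda\ }H^1(G)\xrightarrow{\ \varphi\ }N\quad\text{with }\varphi\lambda=m.$$
We write $\varphi([\sigma])=\sum_e\sigma(e)\varphi_e$ with $\varphi_e\in N$. Let $Z(G)\subset C^1(G)$ be the preimage of $\lambda(N)$. For $\sigma\in Z(G)$, define $\bar\sigma\in N$ by $[\sigma]=\lambda(\bar\sigma)$. This gives a split exact sequence
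$$0\to C^0(G)\to Z(G)\to N\to0.$$

\begin{definition}
An \emph{iterated integral} on a marked graph $G$ is a bilinear map $\beta:Z(G)\times Z(G)\to N$ such that, for all $c\in C^0(G)$ and $\sigma\in Z(G)$,
\begin{equation}\label{eq:beta}
\beta(dc,\sigma)=\sum_ec(e^-)\,\sigma(e)\,\varphi_e,\qquad
\beta(\sigma,dc)=-\sum_e\sigma(e)\,c(e^+)\,\varphi_e .
\end{equation}
\end{definition}

The two resulting values of $\beta(dc,dc')$ differ by $\varphi([d(cc')])=0$. Hence iterated integrals exist, and they form a torsor under $\Hom(N\otimes N,N)$. Given $\beta$, put
\begin{equation}\label{eq:mu}
\mu(\bar\sigma,\bar\sigma')=\beta(\sigma,\sigma')+\beta(\sigma',\sigma)+\sum_e\sigma(e)\,\sigma'(e)\,\varphi_e .
\end{equation}
By \eqref{eq:beta}, the right-hand side vanishes if $\sigma$ or $\sigma'$ is a coboundary. So $\mu:N\times N\to N$ is a well-defined symmetric bilinear map. Since $\sigma(e)^2\equiv\sigma(e)\bmod2$ and $m$ is odd,
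\begin{equation}\label{eq:square}
\mu(x,x)\equiv\varphi\lambda(x)\equiv x\mod 2N .
\end{equation}

We regard an element $\rho=\sum_i\rho_i\otimes x_i$ of $Z(G)\otimes N_\Q$ as an $N_\Q$-valued function on the edges. We say that $\rho$ is \emph{parallel of weight} $w\in\Q^S$ if
$$\rho(e)\wedge\varphi_e=0\ \text{ for all }e\qquad\text{and}\qquad\sum_i\bar\rho_i\otimes x_i=\sum_{s\in S}w_s\,s\otimes s .$$
The weights which occur form a subspace $W(G)\subset\Q^S$. If $\rho$ is parallel, then $\sum_ix_i\wedge\beta(\rho_i,dc)=0$ by \eqref{eq:beta}. We may therefore define linear maps $\delta_\rho:N_\Q\to\bigwedge^2N_\Q$ and $a_\rho:\Q^S\to\bigwedge^3N_\Q$ by
$$\delta_\rho(\bar\sigma)=\sum_ix_i\wedge\beta(\rho_i,\sigma),\qquad a_\rho(w')=\sum_sw'_s\;s\wedge\delta_\rho(s).$$

\begin{lemma}\label{lem:reciprocity}
If $\rho$ and $\rho'$ are parallel of weights $w$ and $w'$, then
\begin{equation}\label{eq:reciprocity}
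a_\rho(w')-a_{\rho'}(w)=\sum_{s,s'}w_sw'_{s'}\;s'\wedge s\wedge\mu(s,s').
\end{equation}
\end{lemma}

\begin{proof}
Write $\rho'=\sum_j\rho'_j\otimes x'_j$. Then $a_\rho(w')=\sum_jx'_j\wedge\delta_\rho(\bar\rho'_j)$, and likewise for $a_{\rho'}(w)$. So the left-hand side of \eqref{eq:reciprocity} is
$$\sum_{i,j}x'_j\wedge x_i\wedge\big(\beta(\rho_i,\rho'_j)+\beta(\rho'_j,\rho_i)\big).$$
By \eqref{eq:mu}, this differs from the right-hand side by $\sum_e\rho'(e)\wedge\rho(e)\wedge\varphi_e$, which is zero.
\end{proof}

\subsection{Invariance under contractions}

A \emph{contraction} $G\to G'$ collapses each connected component of a subgraph to a vertex, and preserves the base vertex and the orientations of the other edges. Pullback embeds $C^i(G')$ into $C^i(G)$, and $H^1(G')$ into $H^1(G)$ as a saturated subgroup. For marked graphs, we require that the latter map commutes with $\lambda$ and $\varphi$. Restriction to $Z(G')\subset Z(G)$ is then an isomorphism between the torsors of iterated integrals, and it does not change $\mu$. Parallel elements pull back to parallel elements, with the same weight and the same $\delta_\rho$.

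We call a marked graph $G$ \emph{wide} if $W(G)$ has codimension at most one in $\Q^S$. Suppose that $G$ is wide and that $\rho$ is parallel of weight zero. By \eqref{eq:reciprocity}, $a_\rho$ vanishes on $W(G)$. So it has rank at most one, and Lemma \ref{lem:rigid} gives $a_\rho=0$. On a wide graph with an iterated integral, we thus have a well-defined bilinear map
$$a_G:W(G)\times\Q^S\to\textstyle\bigwedge^3N_\Q,\qquad a_G(w,w')=a_\rho(w'),$$
where $\rho$ is any parallel element of weight $w$.

\begin{proposition}\label{prop:zigzag}
Let $G_0,\dots,G_n$ be wide marked graphs, such that any two consecutive ones are related by a contraction in one of the two directions. Equip them with iterated integrals which correspond under restriction. Then there is an index $i$ such that, for every $j$, we have $W(G_j)\subset W(G_i)$ and $a_{G_j}$ is the restriction of $a_{G_i}$.
\end{proposition}

\begin{proof}
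For a contraction $G\to G'$, we have $W(G')\subset W(G)$ and $a_{G'}$ is the restriction of $a_G$. Call $G_i$ full if $W(G_i)=\Q^S$. Along a run of consecutive graphs that are not full, the hyperplane $W$ and the map $a$ are constant. This proves the assertion if no graph is full.

Otherwise, it suffices to show that $a_{G_i}=a_{G_j}$ whenever $G_i$ and $G_j$ are full and no graph between them is. These two maps agree on $W\times\Q^S$ for some hyperplane $W$. All our graphs have the same $\mu$, and so \eqref{eq:reciprocity} shows that the maps agree on $\Q^S\times W$ as well. Fix $w\in\Q^S$, and let $\rho$ and $\rho'$ be parallel of weight $w$ on $G_i$ and $G_j$. Then $a_\rho-a_{\rho'}$ has rank at most one. By Lemma \ref{lem:rigid}, applied to $\delta_\rho-\delta_{\rho'}$, it is zero.
\end{proof}

\section{The monodromy obstructs the minimal class}

Let $k$ be an algebraically closed field and let $S\subset N$ be of type $K_{g+1}$ with $g\geq4$, or of type $R_{10}$. Put $B=\Spec k[[t_s\mid s\in S]]$, and let $\overline K$ be an algebraic closure of its function field. The function fields of alterations of $B$ are taken inside $\overline K$.

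\begin{definition}\label{def:type}
A principally polarized abelian variety $A$ over $\overline K$ \emph{degenerates with type $S$} if, for some alteration $B'\to B$ with reduced closed fibre $E$, it extends to a semi-abelian scheme $\mathcal A$ over $B'$ with the following properties:
\begin{enumerate}
\item $\mathcal A|_E$ is the split torus with cocharacter lattice $N$;
\item let $\OO$ be a discrete valuation ring with valuation $v$, and let $\Spec\OO\to B'$ map the generic point to the generic point and the closed point to $E$. Then the monodromy pairing of $\mathcal A_\OO$ is $\sum_sv(t_s)\,s\otimes s$.
\end{enumerate}
\end{definition}

These properties persist under further alterations. By (C), the closed fibre $E$ is always connected. The aim of this section is the following theorem.

\begin{theorem}\label{thm:degeneration}
If $A$ degenerates with type $S$, then $A$ is even.
\end{theorem}

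We begin with the endomorphisms.

\begin{lemma}\label{lem:End}
If $A$ degenerates with type $S$, then $\End(A)=\Z$.
\end{lemma}

\begin{proof}
By (A), an endomorphism $\alpha$ extends to $\mathcal A$ over a suitable normal alteration. It thus acts on $N$, and this action determines $\alpha$, because the reduction is toric. For $v$ as in Definition \ref{def:type}, (B) gives
$$\sum_sv(t_s)\,\alpha(s)\otimes s=\sum_sv(t_s)\,s\otimes\alpha^\vee(s).$$
Taking for $v$ the extensions of monomial valuations, we see that the vectors $(v(t_s))_s$ span $\Q^S$. Hence $\alpha(s)\otimes s=s\otimes\alpha^\vee(s)$ for each $s$. So every $s$ is an eigenvector, and $\alpha$ is a scalar.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:degeneration}]
By Lemma \ref{lem:End}, we have to rule out a curve $C$ over $\overline K$ with a homomorphism $h:JC\to A$ for which $m=hh^\vee$ is odd. Suppose that they exist. The moduli stack of stable pointed curves is proper, cf.\ \cite[\S2.24]{dJ}. So we may assume that $B'$ is normal, that $C$ extends to a stable pointed curve $\mathcal C\to B'$, and that $h$ is defined over the function field of $B'$. By (A), $h$ and $h^\vee$ extend to homomorphisms between $\Pic^0_{\mathcal C/B'}$ and $\mathcal A$.

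For a geometric point $b$ of $B'$, let $G_b$ be the barycentric subdivision of the dual graph of $\mathcal C_b$. Its vertices are the components and the nodes of $\mathcal C_b$. Its edges are the branches at the nodes, oriented from the component to the node. The base vertex is the component which contains the first marked point. A specialization $b'\rightsquigarrow b$ induces a contraction $G_b\to G_{b'}$. For $b$ in $E$, the maps induced by $h^\vee$ and $h$ on cocharacters form a marking $(\lambda,\varphi)$ of $G_b$, and specializations within $E$ respect these markings.

The idea of the proof is as follows. Near a divisor of $B'$ that dominates $\{t_s=0\}$, the class $\lambda(s)$ has an integral representative $\sigma_s$ such that $\sigma_s\otimes s$ is parallel. If one graph carried such representatives for all $s$, then the maps $\nu_s=\beta(\sigma_s,-)$ would contradict Lemma \ref{lem:vK}, by \eqref{eq:square} and \eqref{eq:reciprocity}. In general, these divisors do not meet. We will instead join them through wide graphs and apply Proposition \ref{prop:zigzag}.

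\medskip\noindent\textbf{Step 1.} \emph{After replacing $B'$ by a finite \'etale cover, we can choose for each $b$ in $E$ a class of iterated integrals on $G_b$ modulo $2\Hom(N\otimes N,N)$, compatibly with all specializations in $E$.}

The classes on $G_b$ form a finite set, and specializations induce bijections between these sets. Each $b$ has an \'etale neighbourhood over which the nodes and branches of $\mathcal C_b$ spread out, and over which sections through the components of $\mathcal C_b$ meet all components of all fibres. Over this neighbourhood, every graph is a contraction of $G_b$, compatibly with specialization. Hence our finite sets are the fibres of a finite \'etale cover of $E$. By (C), this cover extends to $B'$. We replace $B'$ by a connected component of the extension, which is again a normal alteration of $B$. This proves the claim.

We call the iterated integrals in the chosen classes \emph{admissible}. As $E$ is connected, they all induce the same map $\mu:V\times V\to V$.

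\medskip\noindent\textbf{Step 2.} \emph{Let $b$ be a geometric point of $E$ and let $\OO_b$ be the strict henselization of $B'$ at $b$. For an edge $e$ of $G_b$, let $xy=f_e$ with $f_e\in\OO_b$ be a local equation of $\mathcal C$ at the node $e^+$. For every homomorphism $v:\Frac(\OO_b)^*/\OO_b^*\to\Q$, the function}
$$\rho_v(e)=\tfrac12\,v(f_e)\,\varphi_e$$
\emph{is parallel of weight $(v(t_s))_s$. In particular, $G_b$ is wide if $|S|-1$ of the $t_s$ are multiplicatively independent modulo $\OO_b^*$.}

We have to show that $\rho_v$ has class $\sum_sv(t_s)\,\lambda(s)\otimes s$ in $H^1(G_b)\otimes N_\Q$. If $v$ is a discrete valuation dominating $\OO_b$, then this is the formula in (B) for $h$. The factor $\frac12$ appears because each node gives two edges.

After clearing denominators, the desired identity says that $v$ vanishes on certain monomials in the $f_e^{\pm1}$ and $t_s^{\pm1}$. So it suffices to see that an element $z\in\Frac(\OO_b)^*$ is a unit if it has value zero for all discrete valuations dominating $\OO_b$. If $z\notin\OO_b$, then by normality, $z^{-1}$ and the maximal ideal of $\OO_b$ lie in a common maximal ideal of $\OO_b[z^{-1}]$. The localization at this ideal is dominated by a discrete valuation $v$, and $v(z)<0$. The same argument applies to $z^{-1}$, which completes Step 2.

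\medskip
Let $B'\to\Spec R\to B$ be the Stein factorization. Then $R$ is a complete normal local domain of dimension $r=|S|$, and $B'\to\Spec R$ is birational with geometrically connected fibres. We call a minimal prime $\fp$ of $t_sR$ an \emph{$s$-prime}. It contains no $t_{s'}$ with $s'\neq s$. Exactly one point of $B'$ lies over $\fp$, and we denote its closure by $D_\fp$.

\medskip\noindent\textbf{Step 3.} \emph{For each $s$-prime $\fp$, there is a linear map $\nu_\fp:V\to V/\langle s\rangle$ with the following property. For every geometric point $b$ of $D_\fp\cap E$, there is $\sigma\in Z(G_b)$ with $\bar\sigma=s$, supported on edges with $\varphi_e\in\Z s$, such that $\beta(\sigma,\sigma')$ reduces to $\nu_\fp(\bar\sigma')$ for all $\sigma'\in Z(G_b)$ and all admissible $\beta$.}

Let $G_\eta$ be the graph at a geometric generic point of $D_\fp$. Let $D$ be the normalization of $D_\fp$ in a finite extension of its function field over which the Galois action on $G_\eta$ is trivial. The closed fibre $D_0$ of $D\to B$ surjects onto $D_\fp\cap E$, and it is connected by (C). Since $D$ is normal, its strict henselizations are domains. So for each geometric point $b$ of $D_0$ there is a canonical contraction $G_b\to G_\eta$, and these contractions are compatible with specialization.

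The germ of $D$ at $b$ defines a prime of height one in the ring $\OO_b$ of Step 2. Let $v$ be the corresponding valuation, scaled so that $v(t_s)=1$. We have $v(f_e)\geq0$, with strict inequality exactly for the edges that survive in $G_\eta$. By Step 2, $\rho_v$ has class $\lambda(s)\otimes s$. Applying $\varphi\otimes1$, we obtain
$$\tfrac12\sum_ev(f_e)\,\varphi_e\otimes\varphi_e=m\,s\otimes s .$$
Evaluating on $u\otimes u$ for the linear forms $u$ with $u(s)=0$, we conclude that $\varphi_e\in\Z s$ for every edge that survives in $G_\eta$.

As $\rho_v$ is supported on these edges, a non-zero multiple of $\lambda(s)$ lies in $H^1(G_\eta)$. This subgroup is saturated, so it contains $\lambda(s)$. The resulting class in $H^1(G_\eta)$ is invariant under specialization, hence independent of $b$. Fix a representative $\sigma\in C^1(G_\eta)$ and pull it back to each $G_b$. By \eqref{eq:beta}, we have $\beta(\sigma,dc)\in\Z s$ for all $c$. So $\beta(\sigma,-)$ induces a linear map $N\to N/\Z s$. Its reduction modulo $2$ does not depend on the admissible $\beta$ and is invariant under specialization. It is therefore constant on $D_0$, and we take it as $\nu_\fp$.

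\medskip\noindent\textbf{Step 4.} \emph{Let $\fp$ be an $s$-prime and $\fp'$ an $s'$-prime, where $s=s'$ is allowed. If both lie in a prime $\fq$ of height two, then there is a zigzag of specializations in $E$ from a point of $D_\fp$ to a point of $D_{\fp'}$ along which all graphs are wide.}

The $t_s$ form a system of parameters of $R$. By the principal ideal theorem, we can choose inductively primes $\fq=\fq_2\subset\fq_3\subset\dots\subset\fq_r$ and elements $s_2,\dots,s_{r-1}\in S$ such that $\fq_i$ has height $i$ and $t_{s_i}\in\fq_{i+1}\setminus\fq_i$. Let $\Omega$ be an algebraic closure of the residue field of $\fq$. By composing valuations, we find a valuation ring $O$ of $\Omega$ which dominates $R/\fq$ and has a prime over each $\fq_i$. Localizing successively at these primes shows that $t_{s_2},\dots,t_{s_{r-1}}$ are multiplicatively independent modulo $O^*$.

Let $\Phi$ be the schematic closure of the connected scheme $B'\times_R\Omega$ in $B'\times_RO$. It is connected, proper and flat over $O$. The ring $O$ is henselian, because $\Omega$ is algebraically closed. So the closed fibre $\Phi_0$ is connected. Since $D_\fp$ surjects onto $\Spec R/\fp$, it has an $\Omega$-point over $\fq$, and this extends to a section of $\Phi\to\Spec O$. Hence the image of $\Phi_0$ in $E$ meets $D_\fp$, and likewise $D_{\fp'}$.

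It remains to show that the graph is wide at the image $b\in E$ of any point $x\in\Phi_0$. By Step 2, it suffices to show that a monomial $t_s^{n}\prod_it_{s_i}^{n_i}$ is a unit at $b$ only if all exponents are zero. The point $x$ is a specialization of a point of $B'\times_R\Omega$. There $t_s$ vanishes, while the $t_{s_i}$ do not. Thus $n=0$. The local ring of $\Phi$ at $x$ is faithfully flat over $O$, and so $\prod_it_{s_i}^{n_i}$ is a unit of $O$. Thus all $n_i$ are zero, which completes Step 4.

\medskip\noindent\textbf{Step 5.} \emph{Conclusion.}

In the situation of Step 4, choose an admissible iterated integral at one end of the zigzag and transport it to the other end. It remains admissible by Step 1. Let $\sigma$ and $\sigma'$ be the cochains of Step 3 at the two ends, and let $\tilde\nu:N\to N/\Z s$ and $\tilde\nu':N\to N/\Z s'$ be the maps which they induce. Let $1_s\in\Q^S$ be the unit vector at $s$. Then $\sigma\otimes s$ is parallel of weight $1_s$, and
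$$a_{\sigma\otimes s}(1_{s''})=s''\wedge s\wedge\tilde\nu(s'')\quad\text{for all }s''\in S.$$
The analogous formula holds for $\sigma'\otimes s'$. By Proposition \ref{prop:zigzag}, both expressions are values of $a_G$ for a single graph $G$ of the zigzag.

If $s=s'$, it follows that $s''\wedge s\wedge(\tilde\nu(s'')-\tilde\nu'(s''))=0$. This is an identity in $\bigwedge^3N$, and reducing it modulo $2$ gives
\begin{equation}\label{eq:same}
\nu_\fp(s'')\equiv\nu_{\fp'}(s'')\mod\langle s,s''\rangle\quad\text{for all }s''\neq s.
\end{equation}
If $s\neq s'$, then \eqref{eq:reciprocity} on $G$ gives $s'\wedge s\wedge(\tilde\nu(s')+\tilde\nu'(s)-\mu(s,s'))=0$, and hence
\begin{equation}\label{eq:different}
\mu(s,s')+\nu_\fp(s')+\nu_{\fp'}(s)\equiv0\mod\langle s,s'\rangle .
\end{equation}

By the connectedness theorem (D), the congruence \eqref{eq:same} holds for any two $s$-primes. For $s\neq s'$, a minimal prime over $(t_s,t_{s'})$ has height two and contains both an $s$-prime and an $s'$-prime. So \eqref{eq:different} holds for one pair $(\fp,\fp')$, and by \eqref{eq:same} it holds for all pairs. Now choose for each $s$ an $s$-prime $\fp$ and a lift $\nu_s:V\to V$ of $\nu_\fp$. In view of \eqref{eq:square}, these maps contradict Lemma \ref{lem:vK}. This finishes the proof.
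\end{proof}

\section{Applications to cubic threefolds}

\subsection{Intermediate Jacobians near the Segre cubic}

Let $U$ be the $\Z$-scheme of non-singular cubic forms in five variables. The Fano scheme of lines $F\to U$ is smooth and projective, and its fibres are geometrically connected surfaces with $h^1(\OO)=5$, see \cite[\S1]{AK}. Their first Betti number is $10$ over $\C$, hence in all characteristics. So their Picard schemes are smooth of dimension five, and $\Pic^0_{F/U}$ is an abelian scheme \cite[Proposition 9.5.20]{Kle}. For a smooth cubic threefold $X$, we let $JX=\Alb F(X)$ be the corresponding fibre of the dual abelian scheme.

Let $P\subset F(X)\times X$ be the universal line. Over $\C$, Clemens and Griffiths \cite{CG} showed that $JX$ is the usual intermediate Jacobian and that
\begin{equation}\label{eq:cylinder}
P_*:H^3(F(X),\Q_\ell)\to H^3(X,\Q_\ell)\quad\text{and}\quad P^t_*:H^3(X,\Q_\ell)\to H^1(F(X),\Q_\ell)
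\end{equation}
are isomorphisms. Moreover, up to sign, the divisor class $P^t\circ P$ induces the principal polarization $\Alb F(X)\to\Pic^0F(X)$. As $U$ is connected, \eqref{eq:cylinder} consists of isomorphisms and $P^t\circ P$ defines a principal polarization in every characteristic. By \cite[\S5]{Ciu}, $JX$ is isomorphic to the intermediate Jacobian considered there.

\begin{proposition}\label{prop:Segre}
Let $k$ be the algebraic closure of a prime field and let $S$ be of type $R_{10}$. Then there is a smooth cubic threefold over $\overline K$ whose intermediate Jacobian degenerates with type $S$.
\end{proposition}

\begin{proof}
Let $\Lambda$ be the ring of Witt vectors of $k$ if $\operatorname{char}k>0$, and let $\Lambda=k$ otherwise. Fix an embedding $\Lambda\subset\C$. In the hyperplane $x_1+x_2+x_3=y_1+y_2+y_3$ of $\CP^5$, consider the family of cubics
\begin{equation}\label{eq:family}
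(1+u_0)\,x_1x_2x_3-y_1y_2y_3+\sum_{i,j=1}^3u_{ij}\,x_i^2y_j=0
\end{equation}
over $\mathbf B=\Spec\Lambda[[u_0,u_{ij}]]$.

In every characteristic, the fibre at $u=0$ has exactly ten singular points. At nine of them, $x_i=y_j=1$ for one pair $(i,j)$ and the other coordinates vanish. The tenth is $(1:\dots:1)$. The tangent cone at each point is of the form $z_1z_2-z_3z_4$ over $\Z$. This is clear for the first nine points. At the tenth, put $x_3=1$, $x_i=1+\xi_i$ and $y_i=1+\eta_i$ for $i=1,2$. The quadratic term is then $(\xi_1-\eta_1-\eta_2)(\xi_2-\eta_1-\eta_2)-\eta_1\eta_2$.

The Hessians are thus invertible. So in an affine chart around each node, the left-hand side of \eqref{eq:family} has a unique critical section through that node. Let $t_s$ be the ten critical values. The matrix of values of $x_1x_2x_3$ and the $x_i^2y_j$ at the nodes is unitriangular. Therefore $\mathbf B=\Spec\Lambda[[t_s]]$, and the family is smooth over $\mathbf B^\circ=\{\prod t_s\neq0\}$. Let $J\to\mathbf B^\circ$ be the family of intermediate Jacobians.

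Over $\C$, the fibre at $u=0$ is the Segre cubic. Its ten vanishing cycles generate a primitive Lagrangian sublattice of the third homology of a nearby fibre, in which they realize the matroid $R_{10}$, see \cite{Gwe} and \cite[\S9]{EGFS}. We identify this sublattice with $N$ and the vanishing cycles, up to sign, with the elements of $S$. By Abhyankar's lemma \cite[XIII.5]{SGA1}, $\pi_1(\mathbf B^\circ)$ is abelian and generated by the inertia groups along the divisors $t_s=0$, which have generic characteristic zero. By comparison with the complex family and the Picard--Lefschetz formula, the $s$-th generator acts on $T_\ell J$ with logarithm $s\otimes s$. In particular, $N\otimes\Z_\ell$ is a constant subsheaf of $T_\ell J$. Moreover, for any discrete valuation ring over $\mathbf B$ whose generic point maps to $\mathbf B^\circ$, inertia acts with logarithm
\begin{equation}\label{eq:log}
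\sum_sv(t_s)\,s\otimes s .
\end{equation}

By Gabber's lemma \cite{Del}, $J$ extends to a semi-abelian scheme $\mathcal A$ over a normal alteration $\mathbf B'\to\mathbf B$. Let $\mathbf E\subset\mathbf B'$ be the locus where all $t_s$ vanish. It is proper over $\Lambda$ and has the same closed fibre as $\mathbf B'$, so it is connected. For a valuation centred at a point $b$ of $\mathbf E$, the tensor \eqref{eq:log} has rank five. Hence $\mathcal A_b$ is a torus, and its Tate module is identified with $N\otimes\Z_\ell$, compatibly with specialization. The cocharacter lattices of these tori thus form a locally constant sheaf on $\mathbf E$ which embeds into the constant sheaf $N\otimes\Z_\ell$. It is therefore constant.

To determine its value, lift a general algebraic arc through $u=0$ in characteristic zero to $\mathbf B'$, after a ramified base change. Over $\C$, the cocharacter lattice of the limit torus along this arc is the lattice of vanishing cycles, which is $N$. So $\mathcal A|_{\mathbf E}$ is the split torus with cocharacter lattice $N$.

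Finally, let $B'$ be an irreducible component of $\mathbf B'\times_\Lambda k$ which dominates $B=\Spec k[[t_s]]$, with its reduced structure. It is an alteration of $B$, because $B$ has codimension at most one in $\mathbf B$. The restriction of $\mathcal A$ to $B'$ has the first property in Definition \ref{def:type}. The second follows from (B) and \eqref{eq:log}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abelian}]
By Proposition \ref{prop:Segre} and Theorem \ref{thm:degeneration}, there is in each characteristic a smooth cubic threefold whose intermediate Jacobian is even. As noted in Section \ref{sec:notations}, the same then holds for the geometric generic cubic over the prime field. Hence it holds for every cubic over $k$ with algebraically independent coefficients.

Now let $S$ be of type $K_{g+1}$, and consider on the dual lattice of $N$ the period pairing $(u,u')\mapsto\prod_st_s^{u(s)u'(s)}$. Mumford's construction \cite[Chapter III]{FC} turns it into a semi-abelian scheme over $B$ whose generic fibre is principally polarized and degenerates with type $S$. By Theorem \ref{thm:degeneration}, the geometric generic fibre is even. The moduli space of principally polarized abelian varieties is irreducible in each characteristic \cite[IV.5.10]{FC}, and we conclude as before.
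\end{proof}

The proof shows that the abelian varieties in Theorem \ref{thm:abelian} are even. In positive characteristic they are also ordinary, because they specialize to abelian varieties with toric reduction.

\subsection{Decompositions of the diagonal}

The following lemma is a characteristic-free special case of an argument of Beckmann and de Gaay Fortman \cite{BGF}, cf.\ \cite[Corollary 1.5]{EGFS}.

\begin{lemma}\label{lem:factor}
Let $A$ be even, let $C$ be a smooth projective connected curve, and let $f:A\to JC$ and $h:JC\to A$ be homomorphisms. Then the integer $hf$ is even.
\end{lemma}

\begin{proof}
We may assume $f\neq0$. The $\ell$-adic class of a one-cycle $z$ on a principally polarized abelian variety lies in $\bigwedge^2T_\ell$. Via the Weil pairing, it defines an endomorphism $e(z)$ of $T_\ell$. We have $e(C)=1$ on $JC$, and $e(h_*z)=h\,e(z)\,h^\vee$. In particular, $e(z)$ is an even integer for every one-cycle $z$ on $A$.

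Let $L$ be the pullback of $\Theta$ under $f^\vee:JC\to A$, which corresponds to the endomorphism $ff^\vee$ of $JC$. Let $W_2$ be the pushforward to $JC$ of the symmetric square of $C$. Its class is $\frac12[C]\wedge[C]$. Contracting with the class of $L$ gives $e(L\cdot W_2)=(L\cdot C)-ff^\vee$. Hence
$$e\big(h_*(L\cdot W_2)\big)=(L\cdot C)\,hh^\vee-(hf)^2 .$$
The left-hand side and $hh^\vee$ are even, and so $hf$ is even.
\end{proof}

Let $X$ be a smooth cubic threefold over an algebraically closed field, with $\End(JX)=\Z$. For $\Gamma\in\CH^3(X\times X)$, the divisor class $P^t\circ\Gamma\circ P$ induces a homomorphism $\Alb F(X)\to\Pic^0F(X)$. This is an integer multiple, say by $\chi(\Gamma)$, of the isomorphism induced by $P^t\circ P$. By \eqref{eq:cylinder}, $\Gamma$ acts on $H^3(X,\Q_\ell)$ as multiplication by $\chi(\Gamma)$. So $\chi$ is a ring homomorphism with $\chi(\Gamma^t)=\chi(\Gamma)$. The next result is a variant of Voisin's criterion \cite{Voi17}.

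\begin{proposition}\label{prop:diagonal}
Assume that $JX$ is even. If the support of $\Gamma$ does not dominate the first factor, then $\chi(\Gamma)$ is even.
\end{proposition}

\begin{proof}
We may assume that $\Gamma$ is a subvariety. Choose a surface in $X$ which contains the image of $\Gamma$ under the first projection and is smooth at the generic point of this image. Let $i:D\to X$ be a resolution of that surface. Then $\Gamma=\tilde\Gamma\circ i^*$ for some $\tilde\Gamma\in\CH^2(D\times X)$, and so
$$\Gamma\circ\Gamma^t=\tilde\Gamma\circ(i^*\circ i_*)\circ\tilde\Gamma^t .$$
The correspondence $i^*\circ i_*$ is a one-cycle on $D\times D$. Normalizing its components, we see that $\Gamma\circ\Gamma^t$ is an integral combination of compositions $\gamma'\circ\gamma$, where $\gamma\in\CH^2(X\times C)$ and $\gamma'\in\CH^2(C\times X)$ for smooth projective curves $C$. The divisor classes $\gamma\circ P$ and $P^t\circ\gamma'$ induce homomorphisms
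$$\Alb F(X)\to JC\to\Pic^0F(X),$$
whose composition is $\pm\chi(\gamma'\circ\gamma)$ times the principal polarization. By Lemma \ref{lem:factor}, $\chi(\gamma'\circ\gamma)$ is even. Hence so is $\chi(\Gamma)^2=\chi(\Gamma\circ\Gamma^t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cubic}]
We have seen that $JX$ is even. If $\Delta_X=X\times x+Z$, then $\chi(Z)=1$, because $X\times x$ acts trivially on $H^3$. By Proposition \ref{prop:diagonal}, the support of $Z$ dominates the first factor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:variation}]
We first argue as in \cite{Voi26}. Let $\psi:X\times\CP^a\dashrightarrow Y\times\CP^a$ be birational, and let $\Gamma_\psi$ be the closure of its graph. Then $\Gamma_\psi^t\circ\Gamma_\psi$ differs from the diagonal by a cycle that does not dominate the first factor \cite[Example 16.1.11]{Ful}. Let $\iota:X\to X\times\CP^a$ be the inclusion at a general point of $\CP^a$, and let $\pi:X\times\CP^a\to X$ be the projection. The correspondence
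$$\Gamma=\pi_*\circ\Gamma_\psi^t\circ\Gamma_\psi\circ\iota_*$$
differs from $\Delta_X$ by a cycle that does not dominate the first factor. By Proposition \ref{prop:diagonal}, $\chi(\Gamma)$ is odd. In particular, pullback along $\pi_*\circ\Gamma_\psi^t$ gives a non-zero map
$$H^3(X,\Q_\ell)\to H^3(Y\times\CP^a,\Q_\ell)=H^3(Y,\Q_\ell).$$
This map is induced by a class in $\CH^3(X\times Y)$. Composing with the universal lines and using \eqref{eq:cylinder}, we get a non-zero homomorphism $JX\to JY$. It is an isogeny, because $JX$ is simple and both varieties have dimension five.

Since $JX$ is ordinary or $\operatorname{char}k=0$, it has only countably many finite subgroup schemes. So there are at most countably many possibilities for $JY$. Each of them has endomorphism ring $\Z$, and hence at most one principal polarization. Over any field, a smooth cubic threefold is determined by its principally polarized intermediate Jacobian, see \cite{CG,Bea} and, in general, \cite[Theorem C]{Ciu}. This gives the countability.

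Finally, let $Z\subsetneq H_{3,3}$ be a closed subset. It is defined over a countable algebraically closed subfield $k_0\subset k$. Choose $X$ with coefficients that are algebraically independent over $k_0$, and suppose that $X$ is stably birational to a cubic $Y$ with $[Y]\in Z$. Then $Y$ is defined over an algebraically closed field $k_1\subset k$ of transcendence degree at most $9$ over $k_0$. As $JY$ is ordinary or $\operatorname{char}k=0$, all its finite subgroup schemes are defined over $k_1$. So $JX$ is defined over $k_1$, together with its unique principal polarization. By the Torelli theorem, the point $[X]\in H_{3,3}(k)$ is fixed by $\operatorname{Aut}(k/k_1)$, and hence it is defined over $k_1$. But its residue field has transcendence degree $10$ over $k_0$, a contradiction. Thus $Z$ misses the class of $X$, and so $H_{3,3}(k)/\!\sim$ has dimension $10$.
\end{proof}

\section{Questions}

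In characteristic $p$, a cubic threefold $X$ and its Frobenius twist $X^{(p)}$ have isogenous intermediate Jacobians. If $p$ is odd, then the Frobenius morphism $X\to X^{(p)}$ has odd degree, so our parity argument cannot separate the two. Any extension of Voisin's Torelli theorem \cite{Voi26} to positive characteristic has to deal with the following.

\begin{question}
Can a very general cubic threefold in characteristic $p$ be stably birational to one of its Frobenius twists $X^{(p^n)}$, $n\geq1$?
\end{question}

Step 4 in the proof of Theorem \ref{thm:degeneration} needs many independent parameters, and so our method gives no examples over global fields. In particular, it leaves open the case of cubic threefolds in \cite[Question 6.3]{Sch-var}.

\begin{question}
Is there a smooth cubic threefold over $\overline\Q$, or over $\overline{\F_p(t)}$, which has no decomposition of the diagonal?
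\end{question}

\end{document}
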